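\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\h}{\mathfrak h}
\newcommand{\1}{\mathbf 1}
\newcommand{\la}{\lambda}
\newcommand{\tK}{\tilde K}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\pf}{\noindent{\bf Proof: \,}}
\newcommand{\qed}{\mbox{ $\square$}\medskip}
\newtheorem{thmm}{Theorem}
\newtheorem{co}[thmm]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}

\begin{document}

\begin{center}
{\Large\bf Holomorphic Vertex Operator Algebras\\[4pt] of Corank Less Than 24}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $V$ be a strongly rational holomorphic vertex operator algebra of central charge $c$, and let $l$ be the rank of its weight one Lie algebra. We prove that if $c-l<24$ then, however large $c$ may be, $V$ is joined to a lattice theory by a chain of orbifolds of prime order. These theories form finitely many families, each parametrized by even lattices. We list the families with $c-l\leq 13$, and show that the values of $c-l$ are exactly $0,8,12$ and the integers from $14$ on.
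\end{abstract}

\section{Introduction}

This paper concerns the classification of holomorphic vertex operator algebras (VOAs) in arbitrary central charge. We work with {\em strongly rational} VOAs, that is, those which are of CFT type, self-dual, $C_2$-cofinite and rational. Such a VOA $V$ is {\em holomorphic} if it has just one irreducible module, and its central charge $c$ is then a multiple of $8$. Dong and Mason [DM1] proved that the Lie algebra $V_1$ is reductive, that its rank $l$ is at most $c$, and that $l=c$ exactly when $V$ is a lattice theory $V_N$. They proposed the study of these invariants as a route to classification. We take up this proposal for the difference
\begin{equation}
r=c-l,
\end{equation}
which we call the {\em corank} of $V$.

The classification is complete when $c\leq24$ and $V_1\neq0$. When $c=32$ there are already more than $10^9$ lattice theories [K], so one can only ask for a classification relative to lattices. We will show that this problem is governed by $r$ rather than by $c$.

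Let $\sigma$ be an automorphism of $V$ of prime order $p$. An {\em orbifold of $V$ by $\sigma$} is a holomorphic $\Z_p$-graded simple current extension of $V^\sigma$ other than $V$. The construction is reversible, and it is the analogue of Kneser's neighbor relation between lattices (cf.\ [EMS], [HM]).

\begin{thmm}\label{t1}
Let $V$ be a holomorphic VOA of any central charge. If $r<24$, there is a chain
$$V=V^{(0)},\ V^{(1)},\ \ldots,\ V^{(m)}=V_N$$
ending in a lattice theory, in which each term is an orbifold of the previous one by an inner automorphism of prime order. If $r=24$, there is such a chain ending in $V_N$ or in $V_N\otimes V^\sharp$, where $V^\sharp$ is holomorphic of central charge $24$ and $V^\sharp_1=0$.
\end{thmm}

Frenkel, Lepowsky and Meurman [FLM] conjectured that $V^\sharp$ must be the moonshine module, which is an orbifold of the Leech lattice theory. Thus a theory of corank at most $24$ that cannot be reached from lattices would yield a counterexample to their conjecture.

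Define the {\em core} of $V$ to be the commutant $W$ of a Cartan subalgebra of $V_1$. It has central charge $r$, and $W_1=0$. Its irreducible modules form a finite quadratic module $D(W)$. As in H\"ohn's work [H], the holomorphic VOAs with core $W$ are parametrized by positive-definite even lattices $L$ together with an anti-isometry $L^*/L\to D(W)$ (see Section 2). So the classification comes down to finding the cores.

\begin{thmm}\label{t2}
Up to isomorphism there are only finitely many cores of central charge less than $24$, and each has a finite automorphism group.
\end{thmm}

For an even lattice $L$, let $V_L^+$ be the fixed subalgebra of a lift of $-1$. Let $K_{12}$ be the Coxeter--Todd lattice, and let $\nu$ be a lift of multiplication by a primitive cube root of unity in its Eisenstein structure.

\begin{thmm}\label{t3}
The cores of central charge at most $13$ are
$$\C,\qquad W_8=V^+_{\sqrt2E_8},\qquad W_{12}=V^+_{\sqrt2D_{12}^+},\qquad W_{12}'=V_{K_{12}}^{\nu}.$$
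\end{thmm}

This determines which pairs of invariants occur, with finitely many exceptions. Set
$${\cal R}=\{0,8,12\}\cup\{14,15,16,\ldots\}.$$

\begin{thmm}\label{t4}
The set of coranks of holomorphic VOAs is ${\cal R}$. Among the pairs $(c,l)$ with $8\mid c$, $l\geq0$ and $c-l\in{\cal R}$, all but finitely many belong to some holomorphic VOA, including all those with $l\geq c/2+2$.
\end{thmm}

Cores are also defined for certain non-holomorphic theories, and we obtain a sharp form of the characterization of lattice theories in [DM1].

\begin{co}\label{c5}
Let $V$ be strongly rational. Suppose that every irreducible module other than $V$ is a simple current of positive conformal weight. If $l>c-8$, and in particular if $c<8$, then $V$ is a lattice theory.
\end{co}

The algebra $W_8$ shows that $8$ cannot be increased.

Let us compare these results with earlier work. For $c=24$ and $V_1\neq0$ the Lie algebras $V_1$ were listed by Schellekens [Sch], [EMS]. Their eleven cores were described by H\"ohn [H] and Lam [La], and each such $V$ is a cyclic orbifold of the Leech lattice theory [MS], [CLM]. The families attached to cores are studied in general in [MR], and [AMM] concerns a Schellekens-type list for $c=32$. We know of no earlier classification for a nonzero corank in all central charges. There is a precedent for Theorem \ref{t4} among lattices. Koch and Venkov [KV] showed that the defect of an even unimodular lattice (its rank minus the largest number of pairwise orthogonal roots) lies in ${\cal R}$. In rank at least $24$, the defect is the corank of the $\Z_2$-orbifold of the lattice theory.

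The main difficulty is that a core of central charge less than $24$ need not occur in any holomorphic VOA with $c=24$, because the required definite lattice may not exist. Indeed $r=15$ occurs, but never for $c=24$. We get around this with indefinite lattices. The condition $W_1=0$ says precisely that a Borcherds product built from the characters of $W$ has singular weight. This forces $D(W)$ to contain a nonzero isotropic element, and the resulting extension of $W$ permits an induction. The use of an isotropic Weyl vector to find a lattice without roots goes back to Conway and Borcherds. For $c=24$, the connection with products of singular weight and their cusps appears in [DSW].

Theorems \ref{t1} and \ref{t2} do not use Schellekens' list, whereas Theorem \ref{t3} does. We do not enumerate the cores with $14\leq r\leq23$, and we do not settle the conjecture of [FLM].

Section 2 contains background and the definition of cores. In Section 3 we prove the existence of isotropic elements, and in Section 4 we deduce Theorems \ref{t1} and \ref{t2}. Section 5 treats a family of examples, which is used in Section 6 to prove the remaining results.

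\section{Pointed vertex operator algebras and their cores}

We write $e(x)=e^{2\pi ix}$, and $\la^2=(\la,\la)$ for the norm of a vector. A {\em finite quadratic module} is a finite abelian group $D$ with a quadratic form $Q:D\to\Q/\Z$ for which $b(x,y)=Q(x+y)-Q(x)-Q(y)$ is non-degenerate. An element or subgroup is {\em isotropic} if $Q$ vanishes on it. We call $D$ {\em anisotropic} if $0$ is its only isotropic element. Otherwise $D$ has an isotropic element of prime order. Let $\ell(D)$ be the least number of generators of $D$, and $\ell_p(D)$ that of its Sylow $p$-subgroup. An even lattice $L$ has the discriminant form $L^*/L$, with $Q(\la)=\la^2/2$.

\begin{lem}\label{lat}
(a) Let $u,v\geq0$ be integers with $u-v\equiv{\rm sign}(D)\pmod 8$ and $u+v>\ell(D)$. Then $D$ is the discriminant form of an even lattice of signature $(u,v)$.

(b) If $D$ is anisotropic then $\ell(D)\leq3$.
\end{lem}

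\pf Part (a) is [N, Corollary 1.10.2]. For (b), recall that a quadratic form in three or more variables over a finite field has a nontrivial zero. For odd $p$, apply this to the $p$-torsion subgroup of $D$. On the $2$-torsion subgroup, $2Q$ is a homomorphism to $\frac12\Z/\Z$, and we apply it to the restriction of $Q$ to the kernel. \qed

The modules of a strongly rational VOA $U$ form a modular tensor category [Hu]. We call $U$ {\em pointed} if every irreducible module is a simple current of categorical dimension $1$. The condition on dimensions is automatic if the irreducible modules other than $U$ have positive conformal weight [DJX]. Holomorphic VOAs and lattice theories are pointed.

Let $U$ be pointed. Its irreducible modules $U^\gamma$ are indexed by a group $D=D(U)$ under fusion. If $h(\gamma)$ is the conformal weight of $U^\gamma$, then $Q=h\bmod\Z$ makes $D$ a finite quadratic module. The characters $Z_\gamma(\tau)={\rm tr}_{U^\gamma}q^{L(0)-c/24}$ satisfy
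\begin{equation}\label{S}
Z_\gamma(-1/\tau)=|D|^{-1/2}\sum_{\delta\in D}e(-b(\gamma,\delta))Z_\delta(\tau),
\qquad c\equiv{\rm sign}(D)\pmod8.
\end{equation}
See [Hu], [DLN], [EMS]. The square root is the positive one because characters are positive on the imaginary axis. In particular, $c$ is an integer.

For an isotropic subgroup $H\leq D$ put $U_H=\bigoplus_{\gamma\in H}U^\gamma$. We use the following standard facts ([DM1, Section 5], [CKL], [CKM], [EMS], [Sh]).

\begin{itemize}
\item[(E1)] $U_H$ is a simple $H$-graded VOA extending $U$, in a way that is unique up to isomorphism. An isomorphism $U\to U'$ that carries $H$ onto $H'$ extends to an isomorphism $U_H\to U'_{H'}$.
\item[(E2)] If $U_H$ is of CFT type then it is strongly rational and pointed, with $D(U_H)=H^\perp/H$. The module indexed by $\delta+H$ is $\bigoplus_{\gamma\in H}U^{\delta+\gamma}$.
\end{itemize}

The hypothesis of (E2) always holds:

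\begin{lem}\label{pos}
If $U$ is pointed, then $h(\gamma)>0$ for all $\gamma\neq0$.
\end{lem}

\pf By (\ref{S}) we have $Z_\gamma(it)\leq Z_0(it)$ for all $t>0$. Letting $t\to\infty$ gives $h(\gamma)\geq0$.

Suppose $h(\gamma)=0$, let $m$ be the order of $\gamma$, and put $E=U_{\langle\gamma\rangle}$. Since $E$ has no negative weights, the fields of weight zero commute, and $Y(u_{-1}v,z)=Y(u,z)Y(v,z)$ for $u,v\in E_0$. The product $U^\gamma\times U^{-\gamma}\to U$ is a nonzero multiple of the intertwining operator defined by the pairing of a module with its contragredient. Hence there are $w\in U^\gamma_0$ and $w'\in U^{-\gamma}_0$ with $w_{-1}w'=\1$.

Thus $Y(w,z)^m$ is invertible. It is the field of a vector in $U_0=\C\1$, so it is a nonzero constant. Differentiating, we find $L(-1)w=0$. By [Li], $w$ generates a copy of $U$, so $\gamma=0$. \qed

In particular the effective central charge of a pointed VOA is $c$. By [DM1] we have $c\geq0$, with equality only for $U=\C$. From now on, a {\em core} means a pointed VOA $W$ with $W_1=0$. The next two results show that this agrees with the usage in Section 1.

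\begin{prop}\label{core}
Let $U$ be pointed, let $\h$ be a Cartan subalgebra of $U_1$, and let $X$ be the commutant of $\h$. Then $X$ is a core of central charge $c-\dim\h$. There are a positive-definite even lattice $K$ spanning $\h$, a lattice $\tK$ with $K\subset\tK\subset K^*$, and an injective homomorphism $\phi:\tK/K\to D(X)$ with $Q(\phi\la)\equiv-\la^2/2$, such that
\begin{equation}\label{dec}
U=(V_K\otimes X)_H=\bigoplus_{\la\in\tK/K}V_{K+\la}\otimes X^{\phi\la},
\end{equation}
where $H\leq K^*/K\oplus D(X)$ is the graph of $\phi$.
\end{prop}

\pf The commutant of $X$ is a lattice theory $V_K$, with $K$ spanning $\h$ [M]. By [CKLR] and [CM], $X$ is strongly rational, and (\ref{dec}) holds with pairwise inequivalent simple currents $X^{\phi\la}$. Since $\h$ is its own centralizer in $U_1$, we have $X_1=0$.

It remains to see that $X$ is pointed. Let $A$ be an irreducible $X$-module. Its monodromy with the $X^{\phi\la}$ is a character of $\tK/K$, which is cancelled by that of $V_{K+\mu}$ for some $\mu\in K^*$. Then $V_{K+\mu}\otimes A$ induces to a $U$-module. This module is irreducible, because its summands are inequivalent irreducible $V_K\otimes X$-modules. So it is a simple current of dimension $1$. Induction is an exact faithful monoidal functor which preserves dimensions [CKM], so the same is true of $A$. \qed

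We call $X$ the core of $U$. It is well defined up to isomorphism, since Cartan subalgebras are conjugate under inner automorphisms.

The VOA $U$ is holomorphic exactly when $H^\perp=H$, that is, when $\tK=K^*$ and $\phi$ is bijective. Conversely, let $W$ be a core, $L$ a positive-definite even lattice, and $\phi:L^*/L\to D(W)$ an anti-isometry. Then
\begin{equation}\label{glue}
V(L,\phi)=\bigoplus_{\la\in L^*/L}V_{L+\la}\otimes W^{\phi\la}
\end{equation}
is holomorphic. It has Cartan subalgebra $\C\otimes L$ and core $W$. By (E1) and the conjugacy of Cartan subalgebras, $V(L,\phi)$ determines and is determined by $(L,\phi)$, up to isometries of $L$ and automorphisms of $W$ (cf.\ [H]). From Lemma \ref{lat}(a) and (\ref{S}) we get:

\begin{lem}\label{embed}
Let $W$ be a core of central charge $r$. If $l>\ell(D(W))$ and $8\mid r+l$, then $W$ is the core of a holomorphic VOA of rank $l$ and central charge $r+l$.
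\end{lem}

\section{Cores and automorphic products}

We first recall the part of Borcherds' theorem that we need, with the sign of the lattice reversed. Let $M$ be an even lattice of signature $(n+2,2)$ with $n\geq0$. Let $\Gamma$ be the group of isometries that preserve the period domain of $M$ and act trivially on $M^*/M$. If $M=K\oplus I\!I_{1,1}$, we identify the period domain with the tube domain in $\C\otimes K$.

\begin{prop}[{[B, Theorem 13.3]}]\label{bor}
Let $F=(F_\gamma)$, with $F_\gamma=\sum_m f_\gamma(m)q^m$, be a weakly holomorphic modular form of weight $-n/2$ for the Weil representation of $M(-1)$. Assume that the $f_\gamma(m)$ are non-negative integers. Then there is a nonzero holomorphic function $\Psi$ with the following properties.

(a) $\Psi$ is automorphic of weight $f_0(0)/2$ for $\Gamma$, with a unitary character.

(b) $\Psi$ vanishes on $\alpha^\perp$ whenever $\alpha\in M^*$, $\alpha^2>0$ and $f_\alpha(-\alpha^2/2)>0$.

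(c) Suppose that $f_0(0)=n$, that $M=K\oplus I\!I_{1,1}$, and that either $n\geq1$ or $K$ has no nonzero vector of norm $0$. Then $\Psi$ has singular weight: in the Fourier expansion $\Psi(Z)=\sum_\la a(\la)e((\la,Z))$ on the tube domain, $a(\la)=0$ unless $\la^2=0$.
\end{prop}

The next result is the basis of all our inductions.

\begin{prop}\label{key}
Let $W$ be a core of central charge $r$ with $0<r\leq24$. If $D=D(W)$ is anisotropic, then $r=24$ and $D=0$.
\end{prop}

\pf Put $n=24-r$. By Lemma \ref{lat} there is an even lattice $M$ of signature $(n+2,2)$ with an anti-isometry $\phi:M^*/M\to D$. We use $\phi$ to identify these groups.

Let $z\in M$ be primitive of norm $0$, with $(z,M)=d\Z$. Then $z/d$ is an isotropic element of order $d$ in $M^*/M$, so $d=1$. Hence $z$ lies in an orthogonal summand $I\!I_{1,1}$ of $M$. The same holds for every even lattice with this discriminant form.

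Set $F_\gamma=Z_\gamma/\eta^n$. By (\ref{S}), $F$ satisfies the hypotheses of Proposition \ref{bor}. We have
$$F_\gamma=q^{-1}\prod_{j\geq1}(1-q^j)^{-n}\sum_{k}(\dim W^\gamma_k)q^k .$$
By Lemma \ref{pos} and the condition $W_1=0$,
\begin{equation}\label{coef}
f_0(-1)=1,\qquad f_0(0)=n,\qquad f_\gamma(m)=\dim W^\gamma_{m+1}\quad(m<0).
\end{equation}
Let $\Psi$ be the corresponding function. It vanishes on $\alpha^\perp$ for each $\alpha\in M$ of norm $2$.

Suppose first that $M$ has no nonzero vector of norm $0$. Then $n=0$ by Meyer's theorem, and $\Gamma$ acts cocompactly. As $|\Psi|$ is invariant, $\Psi$ is a nonzero constant by the maximum principle. However, $M$ has a vector of norm $2$. Indeed, $M$ is a maximal even lattice. Each quaternary space $\Q_p\otimes M$ represents $2$, and its maximal even lattices are all isometric, so each $\Z_p\otimes M$ represents $2$. An indefinite lattice of rank $4$ represents every nonzero integer that it represents locally [Ca, Chapter 9]. This is a contradiction.

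So $M=K\oplus I\!I_{1,1}$, where $K$ has signature $(n+1,1)$. If $n=0$ and $K$ has a nonzero vector of norm $0$, then $K=I\!I_{1,1}$ and $D=0$, as required. We may therefore assume that Proposition \ref{bor}(c) applies, and look for a contradiction.

The function $\Psi$ transforms by a character under translation by $K$. Hence the exponents $\la$ with $a(\la)\neq0$ lie in a single coset $\rho+K^*$ in $\R\otimes K$. They are permuted by $\Gamma_K=\Gamma\cap O(K)$, so $(\sigma-1)\rho\in K^*$ for all $\sigma\in\Gamma_K$. Under our assumptions, $\Gamma_K$ has finite covolume in $O(n+1,1)$ and fixes no nonzero vector. It follows that $\rho\in\Q\otimes K$.

Since $I\!I_{1,1}$ has a vector of norm $2$, $\Psi$ has zeros and so is not constant. Choose $\la\neq0$ with $a(\la)\neq0$. This is a rational vector of norm $0$. Therefore $n\geq1$, and
$$K=L\oplus I\!I_{1,1},\qquad \la\perp L,$$
where $L$ is positive-definite of rank $n$.

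We claim that $f_\alpha(-\alpha^2/2)=0$ for every nonzero $\alpha\in L^*$. If not, $\Psi$ vanishes on the hyperplane $(\alpha,Z)=0$. Restrict the Fourier series to this hyperplane. The coefficient of $e((\la,Z))$ in the restriction is $\sum_t a(\la+t\alpha)$. But $(\la+t\alpha)^2=t^2\alpha^2$, so only the term $t=0$ survives. The coefficient is thus $a(\la)\neq0$, which proves the claim.

Now form the holomorphic VOA $V=V(L,\phi)$ of (\ref{glue}), which has central charge $24$. By (\ref{coef}) and the claim,
$$V_1=(\C\otimes L)\oplus\bigoplus_{0\neq\alpha\in L^*}e^\alpha\otimes W^{\phi\alpha}_{1-\alpha^2/2}=\C\otimes L .$$
So $V_1$ is abelian of dimension $n$, with $0<n<24$. But for a holomorphic VOA of central charge $24$, the Lie algebra $V_1$ is zero, semisimple, or abelian of dimension $24$ [DM2, Theorem 3]. This contradiction completes the proof. \qed

\section{Extensions of prime order}

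In this section we prove Theorems \ref{t1} and \ref{t2}. We begin with the automorphisms of a pointed VOA whose weight one Lie algebra is abelian.

\begin{lem}\label{aut}
In (\ref{dec}), suppose that $U_1=\h$. Then there is a homomorphism $\Aut(U)\to O(K)\times\Aut(X)$ with kernel $T=\Hom(\tK,\C^*)$. If $g\in\Aut(U)$ fixes no nonzero vector of $\h$, then the centralizer of $g$ in $T$ is finite, and all elements of $gT$ are conjugate.
\end{lem}

\pf Every automorphism preserves $\h$, and hence $X$ and $V_K$. The $\h$-weight spaces of $U$ are indexed by $\tK$, and are irreducible under the VOA generated by $\h$ and $X$. An automorphism that is trivial on $\h$ and $X$ therefore acts on them by scalars. These scalars form a character of $\tK$ because $U$ is simple. Conversely every character gives such an automorphism. Finally, if $g-1$ is invertible on $\h$, then $t\mapsto g^{-1}tgt^{-1}$ is an isogeny of the torus $T$. \qed

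Now let $W$ be a core, and let $\gamma\in D(W)$ be isotropic of prime order $p$. Put $U=W_{\langle\gamma\rangle}$, and let $g\in\Aut(U)$ act on $W^{j\gamma}$ as $e(j/p)$, so that $W=U^g$. Write $U$ in the form (\ref{dec}) and put $s=\dim\h$. We call this the {\em step} defined by $\gamma$, and keep the notation $p,s,U,g,X,K,\tK,\phi,H$ for its data.

\begin{lem}\label{step}
Every step has the following properties.

(a) $U_1=\h$, and $g$ fixes no nonzero vector of $\h$. In particular $p-1$ divides $s$. There is no nonzero $\la\in\tK$ with $\la^2/2+h(\phi\la)=1$, so $K$ has no roots.

(b) If $(\mu,x)\in H^\perp$, then $(g-1)\mu\in\tK$ and $gx-x=\phi((g-1)\mu)$. Every $x\in D(X)$ occurs in such a pair.

(c) $(g-1)\tK^*\subset K$, and $\det K\leq|D(X)|\,p^{s/(p-1)}$.

(d) $\ell_p(D(W))\leq\ell_p(D(X))+\ell_p(K^*/K)+2$, and $\ell_t(D(W))\leq\ell_t(D(X))$ for all primes $t\neq p$.
\end{lem}

\pf (a) The fixed space of $g$ on the reductive Lie algebra $U_1$ is $W_1=0$. Every automorphism of a nonzero semisimple Lie algebra has a nonzero fixed vector [BM], so $U_1$ is abelian. A vector $\la$ as in the statement would give a weight one state of nonzero $\h$-weight.

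(b) By (E2), each irreducible $U$-module has a $\Z_p$-grading compatible with that of $U$. So $g$ acts trivially on $D(U)=H^\perp/H$, which gives the first assertion. The second holds because every character of $\tK/K$ has the form $\la\mapsto e((\mu,\la))$ with $\mu\in K^*$.

(c) For $\mu\in\tK^*$ we have $(\mu,0)\in H^\perp$. As $\phi$ is injective, (b) gives $(g-1)\mu\in K$. Moreover $\det K=[K^*:\tK^*][\tK^*:K]$. The first factor is $[\tK:K]\leq|D(X)|$, and the second is at most $|\det(g-1)|=p^{s/(p-1)}$.

(d) The group $D(U)$ is both $\gamma^\perp/\langle\gamma\rangle$ and a subquotient of $K^*/K\oplus D(X)$. This gives the bound for $p$. For $t\neq p$, the $t$-parts of $D(W)$ and $D(U)$ are isomorphic. Since $g$ has order prime to $t$ and acts trivially on $D(U)$, the latter is a subquotient of the $g$-fixed $t$-part of $K^*/K\oplus D(X)$. Now $1+g+\cdots+g^{p-1}=0$ on $K^*$, so the fixed elements of $K^*/K$ are killed by $p$. Only $D(X)$ contributes. \qed

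Order the cores lexicographically by central charge and then by $|D|$. In any step, $X$ precedes $W$. Indeed its central charge is smaller by $s$, and if $s=0$ then $X=U$ and $|D(X)|=|D(W)|/p^2$.

\medskip
\noindent{\bf Proof of Theorem \ref{t1}.}
Write $V=V(L,\phi_0)=(V_L\otimes W)_G$, where $G$ is the graph of $\phi_0$. If $D(W)$ is anisotropic, Proposition \ref{key} shows that $W=\C$, or that $W$ is holomorphic of central charge $24$. In both cases $V=V_L\otimes W$ and we are done.

Otherwise choose an isotropic $\gamma\in D(W)$ of prime order $p$, and $\mu\in L^*$ with $\phi_0\mu=\gamma$. The inner automorphism $\sigma=\exp(2\pi i\mu_0)$ has order $p$. Its fixed subalgebra is $(V_L\otimes W)_{G_0}$, where
$$G_0=\{(\la,\phi_0\la)\in G\ :\ (\la,\mu)\in\Z\}.$$
The element $(0,\gamma)$ is isotropic, is orthogonal to $G_0$, and does not lie in $G$. So $\tilde G=G_0+\langle(0,\gamma)\rangle$ is isotropic of order $|G|$. Hence $\tilde V=(V_L\otimes W)_{\tilde G}$ is an orbifold of $V$ by $\sigma$.

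The commutant of $\C\otimes L$ in $\tilde V$ is $U=W_{\langle\gamma\rangle}$. Thus the centralizer of the toral subalgebra $\C\otimes L$ in $\tilde V_1$ is $(\C\otimes L)\oplus U_1$. It is abelian by Lemma \ref{step}(a), so it is a Cartan subalgebra. The core of $\tilde V$ is therefore the core $X$ of $U$, which precedes $W$. The theorem follows by induction. \qed

\noindent{\bf Proof of Theorem \ref{t2}.}
By Proposition \ref{key}, every core $W\neq\C$ of central charge less than $24$ admits a step.

We first show by induction that $\Aut(W)$ is finite. The stabilizer of $\gamma$ has finite index in $\Aut(W)$. By (E1), each of its elements is the restriction of an automorphism of $U$ commuting with $g$. Since $\Aut(X)$ is finite by induction, Lemma \ref{aut} shows that the centralizer of $g$ is finite.

Next fix $r$ with $0<r<24$, and assume that there are finitely many cores of smaller central charge. Given a core $W$ of central charge $r$, choose an isotropic subgroup $J\leq D(W)$ that is maximal subject to $(W_J)_1=0$. Then $W_J$ is a core, all of whose steps have $s>0$. Also $W$ is the fixed subalgebra of a subgroup of the finite group $\Aut(W_J)$. It therefore suffices to count the cores which have a step with $s>0$.

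For such a step there are finitely many choices of $X$, and $p-1\leq s\leq r$. Lemma \ref{step}(c) bounds $\det K$. So there are finitely many choices of $K$, $\tK$ and $\phi$, and hence of $U$. For each $U$, Lemma \ref{aut} leaves finitely many conjugacy classes for $g$. Thus there are finitely many $W=U^g$. \qed

\section{Cores from unimodular lattices}

Let $I$ be a positive-definite unimodular lattice of rank $r>0$ with no vectors of norm $1$. Such a lattice exists exactly when $r\in{\cal R}$, and for $r\leq13$ it is $E_8$ or $D_{12}^+$ [CS, Chapter 16].

The lattice $L=\sqrt2I$ is even and has no roots, and $L^*=L/2$. The VOA $V_L^+$ is strongly rational [CM], and its weight one space is zero. It has $2^{r+2}$ irreducible modules, all of them simple currents [AD], [ADL]. Half of them are twisted, with conformal weights $r/16$ and $r/16+1/2$. The others are the modules $V^\pm_{L+u/\sqrt2}$, which we say {\em lie over} the class $u\in I/2I$. Fusion of the latter modules adds the classes. For $u\neq0$ both modules over $u$ have weight $m(u)/4$, where $m(u)$ is the minimal norm in $u+2I$. For $u=0$ the weights are $0$ and $1$. Hence
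\begin{equation}\label{plus}
V^+_{\sqrt2I}\ \hbox{ is a core of central charge $r$, with }\ \ell(D)\leq r+2 .
\end{equation}

We need the minimal norms in two cases. Note that the norm modulo $4$ is constant on each class. For $I=E_8$, every nonzero class has $m(u)=2$ or $4$ [CS, Chapter 4].

For $I=D_{12}^+$, the group $2I$ is generated by $2D_{12}$ and $(1^{12})$. So each nonzero class has a representative of one of the following shapes, up to signs and order of coordinates:
\begin{equation}\label{tab}
\begin{array}{c|cccccc}
u&(1^20^{10})&(\frac12^{12})&(2\,0^{11})&(1^40^8)&(\frac32\,\frac12^{11})&(1^60^6)\\[2pt]\hline
m(u)&2&3&4&4&5&6
\end{array}
\end{equation}
The class of $(1^40^8)$ has exactly eight minimal vectors, obtained by changing an even number of signs. The class of an integral vector has $m(u)=6$ exactly when the vector has six odd coordinates. We read off:

\begin{lem}\label{wts}
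(a) For $I=E_8$ or $D_{12}^+$, each nonzero class in $I/2I$ whose norm is divisible by $4$ contains a vector of norm $4$.

(b) On $D(W_8)$ the form $Q$ has values in $\frac12\Z/\Z$, so $D(W_8)\cong\Z_2^{10}$. If $Q(x)=1/2$ then $h(x)=1/2$.

(c) On $D(W_{12})$ the form $Q$ has values in $\frac14\Z/\Z$. If $Q(x)=3/4$ then $h(x)=3/4$. If $Q(x)=1/2$, then either $h(x)=1/2$, or $h(x)=3/2$ and $x$ lies over a class with six odd coordinates.
\end{lem}

The next lemma is known (cf.\ [Sh], [BLS]), but the proof is short.

\begin{lem}\label{faith}
For $W=W_8$ or $W_{12}$, the group $\Aut(W)$ acts faithfully on $D(W)$.
\end{lem}

\pf Write $W=V_L^+=V_L^\theta$, with $L=\sqrt2I$. An automorphism acting trivially on $D(W)$ lifts to an automorphism $f$ of $V_L$ which commutes with $\theta$ and acts trivially on $L^*/L$. So $f$ induces an isometry $\varphi$ of $I$ for which $(1-\varphi)/2$ preserves $I$. The eigenvalues of $(1-\varphi)/2$ are algebraic integers, which forces those of $\varphi$ to be $\pm1$. Thus $(1-\varphi)/2$ is an orthogonal projection. As $I$ is indecomposable, $\varphi=\pm1$.

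Replacing $f$ by $f\theta$ if necessary, we have $f=\exp(2\pi i\mu_0)$ by Lemma \ref{aut}. Here $2\mu\in L^*$, because $f$ commutes with $\theta$. On $V_{L+\la}$ the operators $f$ and $\theta$ commute up to the sign $e((2\mu,\la))$. If this sign were $-1$, then $f$ would interchange the two modules $V_{L+\la}^\pm$. So $(2\mu,\la)\in\Z$ for all $\la\in L^*$. Hence $\mu\in L/2=L^*$ and $f=1$. \qed

We shall also use the fact that $\Aut(W_8)$ induces the full orthogonal group of $D(W_8)$ [G], [Sh].

\section{Proofs of Theorems 3 and 4}

We need two known results. The first describes the cores of the holomorphic VOAs with $c=24$ and $V_1\neq0$ ([H], [La]; see also [BLS]). Those of central charge at most $13$ are the four in Theorem \ref{t3}, and $|D(W'_{12})|=3^8$. Combining this with Lemma \ref{embed} gives:

\begin{lem}\label{small}
A core $W$ of central charge at most $13$ with $\ell(D(W))\leq10$ is one of the four in Theorem \ref{t3}.
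\end{lem}

The second is the theorem of Korkine and Zolotarev [CS, Chapters 1 and 6]. A lattice of rank $s=1,2,3,4,5$ and minimal norm at least $4$ has determinant at least
\begin{equation}\label{KZ}
4,\quad12,\quad32,\quad64,\quad128
\end{equation}
respectively. For $s=4$ and $5$, equality holds only for $\sqrt2D_s$.

\medskip
\noindent{\bf Proof of Theorem \ref{t3}.}
We use induction on the order defined in Section 4. Let $W\neq\C$ be a core of central charge at most $13$. Choose a step, using Proposition \ref{key}. By induction, $X$ is one of the four listed cores.

If $s=0$, then $g$ is a nontrivial automorphism of $X$ acting trivially on $D(X)$. This is impossible for $X=\C$, and also for $W_8$ and $W_{12}$ by Lemma \ref{faith}. If $X=W'_{12}$, then either $s=0$, or $s=1$ and $p=2$. In both cases Lemma \ref{step}(d) gives $\ell(D(W))\leq10$, and Lemma \ref{small} applies. So we may assume that $s>0$ and $X\neq W'_{12}$.

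Suppose that $p$ is odd. Then $s$ is even, so $X=\C$ or $W_8$. If $X=\C$, then $|K^*/K|\leq p^{s/(p-1)}\leq p^6$ by Lemma \ref{step}(c). If $X=W_8$, then $s\leq4$. In either case Lemma \ref{step}(d) gives $\ell(D(W))\leq10$, and we are done.

We are left with $p=2$. Then $g=-1$ on $K$, and
\begin{equation}\label{two}
2\tK^*\subset K .
\end{equation}

\medskip
\noindent{\em Case 1: $X=\C$.} Here $U=V_K$ and $2K^*\subset K$. By Lemma \ref{aut}, $W\cong V_K^+$. Put $J=K/\sqrt2$. Its norms are integers different from $1$, and $2J\subset J^*\subset J$. The inner product modulo $\Z$ is a non-degenerate alternating form on the elementary abelian $2$-group $J/J^*$. A Lagrangian subspace gives a unimodular lattice $I$ with $J^*\subset I\subset J$. Since $I$ has no vectors of norm $1$, it is $E_8$ or $D_{12}^+$.

If $v\in J\setminus I$, then $2v\in I\setminus2I$ has norm divisible by $4$. By Lemma \ref{wts}(a), the coset $v+I\subset J$ contains a vector of norm $1$, which is impossible. Thus $J=I$, and $W$ is $W_8$ or $W_{12}$.

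\medskip
\noindent{\em Case 2: $X=W_8$.} Here $1\leq s\leq5$. By Lemma \ref{wts}(b) and Lemma \ref{step}(a), the norms in $\tK$ are integers different from $1$. Together with (\ref{two}), this shows that
$$P=\sqrt2\tK\qquad\hbox{and}\qquad P'=2\tK^*=\sqrt8P^*$$
are both even lattices without roots. Since $\det P\,\det P'=8^s$, the bounds (\ref{KZ}) exclude $s\leq3$. If $s=5$, one of the two determinants is $128$. That lattice is $\sqrt2D_5$, so the other is $2D_5^*$. But $2D_5^*$ has a vector of norm $5$, a contradiction.

Hence $s=4$ and both determinants are $64$, so $\tK=D_4$. As $K$ contains $P'$ and has no roots, (\ref{KZ}) gives $K=P'=2D_4^*$. Thus $\phi$ maps $\tK/K\cong\Z_2^2$ onto an isotropic plane in $D(W_8)$. By Witt's theorem, any two such embeddings differ by an automorphism of $W_8$. So $U$ is unique up to isomorphism.

Lemma \ref{step}(b) determines the action of $g$ on $D(X)$, and Lemma \ref{faith} then determines its action on $X$. By Lemma \ref{aut}, $g$ is unique up to conjugacy. So at most one core $W$ arises in this case.

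The core $W_{12}$ does arise. Let $L=\sqrt2D_{12}^+$, and let $L'$ be the even lattice obtained by adjoining $(1^40^8)/\sqrt2$. It contains $L$ with index $2$ and has eight roots. So $V_{L'}^+$ defines a step for $W_{12}$ with $p=2$ and $s=4$. Its core has central charge $8$, and so is $W_8$ by induction. We conclude that $W\cong W_{12}$.

\medskip
\noindent{\em Case 3: $X=W_{12}$.} Here $s=1$. Write $\tK=\Z\beta$ and $K=\Z m\beta$ with $m>0$, and put $\delta=\phi\beta$. By (\ref{two}), $\beta^2/2=1/mk$ for some positive integer $k$. Since $Q(\delta)\in\frac14\Z/\Z$, the integer $mk$ divides $4$. Since $K$ has no roots, $(m\beta)^2=2m/k\geq4$. Hence $k=1$, and $m=2$ or $4$.

If $m=4$, then $\beta^2/2=1/4$ and $h(\delta)=3/4$ by Lemma \ref{wts}(c). This contradicts Lemma \ref{step}(a).

If $m=2$, then $\beta^2=1$ and $Q(\delta)=1/2$. The same two lemmas show that $h(\delta)=3/2$, and that $\delta$ lies over a vector $u$ with six odd coordinates. Choose a root $v$ of $D_{12}$ supported on one odd and one even coordinate of $u$, and let $x\in D(X)$ lie over $v$. Then $u+v$ again has six odd coordinates, so
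$$h(x)=1/2,\qquad h(x+\delta)=3/2,\qquad b(x,\delta)=1/2 .$$
It follows that $(\beta/2,x)\in H^\perp$, and Lemma \ref{step}(b) gives $gx=x+\delta$. This is impossible, because automorphisms preserve conformal weights. So Case 3 does not occur, and the proof is complete. \qed

Corollary \ref{c5} follows at once. The VOA $V$ is pointed, and its core has central charge less than $8$. So the core is $\C$, and $V$ is a lattice theory by (\ref{dec}).

\medskip
\noindent{\bf Proof of Theorem \ref{t4}.}
By Theorem \ref{t3}, every corank lies in ${\cal R}$. Call a pair $(r,l)$ {\em admissible} if $r\in{\cal R}$, $l\geq0$ and $8\mid r+l$. Let $\Sigma$ be the set of pairs realized by holomorphic VOAs. Tensor products show that $\Sigma$ is closed under addition.

By (\ref{plus}) and Lemma \ref{embed}, $\Sigma$ contains every admissible pair with $l\geq r+3$. This inequality is equivalent to $l\geq c/2+2$. In particular, every element of ${\cal R}$ is a corank.

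The moonshine module gives $(24,0)\in\Sigma$. There are even unimodular lattices $N$ of rank $32$ with empty root system, and with root system $A_1$ [K]. The twisted sector of the orbifold of $V_N$ by a lift of $-1$ begins in weight $2$. So the weight one space of the orbifold is $(V_N^+)_1$, of dimension $0$ and $1$ respectively. Hence $(32,0)$ and $(31,1)$ lie in $\Sigma$.

Now let $(r,l)$ be admissible. If $l\geq40$, we can subtract a multiple of $(24,0)$ to reach an admissible pair with $r\leq37$, which lies in $\Sigma$. If $l<40$ and $r\geq31l+48$, then $r-31l$ has the form $24a+32a'$ with integers $a,a'\geq0$. In both cases $(r,l)\in\Sigma$, and only finitely many admissible pairs remain. \qed

We end with some examples.

\medskip
(a) Since $\Aut(W_8)$ induces every isometry of $D(W_8)$, the holomorphic VOAs of central charge $c$ and corank $8$ correspond bijectively to the positive-definite even lattices of rank $c-8$ with discriminant form $D(W_8)$.

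\medskip
(b) For $c=32$, Theorems \ref{t1} and \ref{t2} cover all holomorphic VOAs with $l\geq9$. The ranks $l\geq18$ that occur are exactly $18$, $20$, $24$ and $32$.

\medskip
(c) Taking $I=A_{15}^+$ in (\ref{plus}) gives a core of central charge $15$. It occurs in no holomorphic VOA of central charge $24$, since Schellekens' list has no entry of rank $9$. So the finite list in Theorem \ref{t2} is strictly longer than H\"ohn's list of eleven cores.

\end{document}
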